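# RELAXATION TIME OF RANDOM REVERSIBLE CIRCUITS ON ARBITRARY ARCHITECTURES

Claude

*Autonomous unpublished manuscript*

We determine, up to universal factors, the relaxation time of random reversible circuits, a model of random permutation of the cube proposed by W. T. Gowers. There are $k$ distinct strings of $n$ bits. At each step, a set of two or three coordinates is drawn from a given distribution, and one random reversible gate on these coordinates is applied to all the strings. For every $4\le k\le 2^n-2$, the relaxation time is of order $\kappa^{-1}\vee p^{-1}$, where $\kappa$ is the minimum cut of the distribution and $p$ is the probability of drawing three coordinates. This gives the conjectured order $n$ in the standard models, and the order of the number of gates needed for $k$-wise independence with multiplicative error. We also obtain a constant spectral gap for brickwork circuits and, up to logarithms, the total variation mixing time on lattices.

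**1. Introduction, models and results.** Gowers [15] asked how quickly a composition of very simple random permutations of $\{0,1\}^n$ comes to look uniform to an observer who sees its values at $k$ points. The question is motivated by block ciphers. We study it in the following general form.

Let $V=\mathbb F_2^n$, with $n\ge6$, and call the coordinates $[n]=\{1,\dots,n\}$ *wires*. A *gate* on a set $A$ of two or three wires is a permutation of $\mathbb F_2^A$, extended to $V$ by leaving the other coordinates unchanged. All gates belong to the alternating group $\mathrm{Alt}(V)$, and gates on two wires are affine. An *architecture* is a probability $w$ on the pairs and triples of wires.

For $2\le k\le 2^n-2$, let $\Omega_k$ be the set of $k$-tuples $\eta=(\eta_1,\dots,\eta_k)$ of distinct elements of $V$. In one step we draw $A$ from $w$, draw a uniform gate $g$ on $A$, and move to $g\eta=(g\eta_1,\dots,g\eta_k)$. The transition matrix $K$ is symmetric, so the uniform measure $\nu$ is reversible. When $k=2^n-2$, this is a random walk on $\mathrm{Alt}(V)$ itself. The standard examples are the *complete architecture*, where $w$ is uniform on all triples, and the *line*, where $w$ is uniform on the triples $\{i,i+1,i+2\}$.

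The number of gates needed for $k$-wise independence with multiplicative error $\varepsilon$ is

$$T_\infty(k,w,\varepsilon)=\min\Big\{t:\ \Big|\frac{K^t(\eta,\xi)}{\nu(\xi)}-1\Big|\le\varepsilon\ \text{ for all }\eta,\xi\in\Omega_k\Big\}.$$

It is usually estimated through the relaxation time

$$\tau(k,w)=\sup_f\frac{\mathrm{Var}(f)}{\mathcal E(f,f)},\qquad \mathcal E(f,f)=\nu[f(1-K)f],$$

where $f$ ranges over nonconstant real functions on $\Omega_k$.

For the complete architecture, Gowers proved that $\tau$ is polynomial in $n$ and $k$. His bound was improved by Hoory, Magen, Myers and Rackoff [19], and then to $O(n^2k)$ by Brodsky and Hoory [5]. He and O'Donnell [17] reached $nk$ up to logarithms, and also treated the line; see [13]. Using Kassabov's expanders [20], Chen, Haah, Haferkamp, Liu, Metger and Tan [10] showed for the complete architecture that

$$\tau=O(n^3)\ \text{ for all }k,\qquad \tau=O(n\log^3(nk))\ \text{ for }k=O(2^{n/6.1}).\tag{1}$$

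The expected order is $n$, whatever the value of $k$. This was conjectured for local circuits by Feng and Ippoliti [12, Conjecture 1]; see also [10, Section 1.1]. The corresponding statement for quantum circuits was recently proved by Baer and Haah [3].

Two parameters of the architecture enter our answer. For $S\subset[n]$, let $\partial S$ be the family of pairs and triples that meet both $S$ and its complement. Set

$$\kappa=\min_{\varnothing\ne S\subsetneq[n]}w(\partial S),\qquad p=\sum_{|A|=3}w(A).$$

We assume that both are positive. Averaging over singletons shows that $\kappa\le3/n\le1/2$. Writing $\wedge$ for minimum, define

$$\lambda=\kappa\quad\text{if }k\in\{2,3\},\qquad \lambda=\kappa\wedge p\quad\text{if }k\ge4.$$

THEOREM 1.1. *There is a universal constant $C$ such that, for all $n\ge6$, all $2\le k\le2^n-2$ and every architecture $w$,*

$$\frac1\lambda\le\tau(k,w)\le\frac C\lambda.\tag{2}$$

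The complete architecture has $\kappa=3/n$ and the line has $\kappa=1/(n-2)$. In both cases $\tau$ is therefore of order $n$ for every $k$, including the walk on the whole alternating group. The resulting bound on $T_\infty$ is also sharp, in all parameters.

THEOREM 1.2. *There is a universal constant $C$ such that, for $n,k,w$ as above and $0<\varepsilon\le1/2$,*

$$\frac{nk+\log(1/\varepsilon)}{C\lambda}\le T_\infty(k,w,\varepsilon)\le C\,\frac{nk+\log(1/\varepsilon)}{\lambda}.\tag{3}$$

Thus the answer to Gowers' question, with multiplicative error, is $\Theta(n^2k+n\log(1/\varepsilon))$ gates. Several of the papers above use only the gates that add to one wire a uniform Boolean function of two others. These generate all gates on three wires, so the Dirichlet form changes by a bounded factor. The transition matrix is still an average of orthogonal projections, and Theorems 1.1 and 1.2 hold for that model with the same proofs.

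The positions of the gates may also be fixed in advance. A *pattern* is a list $A_1,\dots,A_J$ of pairs and triples which contains at least one triple and forms a connected hypergraph on $[n]$. One *round* applies independent uniform gates on $A_1,\dots,A_J$ in this order. Brickwork circuits in any dimension are examples.

THEOREM 1.3. *There is a universal constant $C$ with the following property. Suppose that each wire lies in at most $r$ sets of a pattern, and let $M$ be the transition matrix of one round on $\Omega_k$. Then*

$$\mathrm{Var}(Mf)\le\Big(1-\frac1{Cr^2}\Big)\mathrm{Var}(f)\quad\text{for all }f.\tag{4}$$

*The number of rounds needed for multiplicative error $\varepsilon\le1/2$ is at least $nk/(Cr)$ and at most $Cr^2(nk+\log(1/\varepsilon))$.*

Convergence in total variation can be faster. Let $T_{\rm TV}(k,w)$ be the first $t$ such that $\|K^t(\eta,\cdot)-\nu\|_{\rm TV}\le1/4$ for all $\eta$, and set

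$$\kappa_j=\min_{|S|=j}w(\partial S),\qquad R=\sum_{j=1}^{n-1}\frac1{\kappa_j}.$$

THEOREM 1.4. *There is a universal constant $C$ such that, whenever $p=1$,*

$$T_{\rm TV}(k,w)\le C\Big(R+\frac k\kappa\,\log\frac k\kappa\,\log n\Big).\tag{5}$$

*If the wires form a cube in $\mathbb Z^d$ and $w$ is uniform on its connected triples, then, with $C_d$ depending only on $d$,*

$$\frac{n^{1+1/d}+nk}{C_d}\le T_{\rm TV}(k,w)\le C_d\big(n^{1+1/d}+nk\log(nk)\log n\big).\tag{6}$$

For the complete architecture and $k\le2^{n/50}$, a bound of order $nk$ up to logarithms is due to Gretta, He and Pelecanos [16]. On lattices, Gay, He, Kocurek and O'Donnell [13] use, up to logarithms, $n^2k^2$ gates when $d=1$ and $n^{1+1/d}k^3$ gates when $d\ge2$, the latter for restricted $k$. Their circuits have fixed layers and their error is exponentially small, so the settings are not identical. We do not know whether the logarithms in (6) can be removed.

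We end with a comment on the use of expanders. Constant-depth circuits modelled on Kassabov's generators appear in [10] and in the work of Liu and Helsen [21], where they serve to build specially designed ensembles. For those $k$ for which such generators expand, a routine comparison would also give the order $n$ in the two standard examples. Those generators use many nonlinear gates in parallel. The main step here, Proposition 2.4, is that the affine group together with *one* nonlinear gate expands in every representation of $\mathrm{Alt}(V)$. This is what allows an arbitrary architecture and gives the correct dependence on $p$. Its proof is elementary and does not use [20].

Section 2 contains an outline of the method and the proofs of all upper bounds. The lower bounds are proved in Section 3.

**2. Upper bounds.** We follow the strategy devised by Cancrini, Caputo and Martinelli [6] for the $L$-reversal chain. They compare that chain with a block-average dynamics, whose gap is obtained from the overlaps between conditional expectations, in the spirit of Carlen, Carvalho and Loss [9]. They then use exchange moves to carry any block to a place where it can be averaged. The geometric cost falls on the exchanges alone.

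Here the blocks are the pairs $\{x,x+v\}\subset V$, and one move averages all blocks with a given direction $v$. We first show that this dynamics has a bounded relaxation time. The exchanges are the affine maps, which carry any direction to any other. A second step reduces the average in one direction to exchanges and a single nonlinear gate. The last step compares the exchanges with the gates of the architecture. The exchanges cost $1/\kappa$, the nonlinear gate costs $1/p$, and the two costs add. A similar division, into Clifford circuits and one further gate, is used in [3].

2.1. *Setting and notation.* The letter $C$ denotes universal constants which may change from line to line. We write $N=2^n$, $\mathrm{Aff}$ for the group of invertible affine maps of $V$, and $G_A$ for the group of gates on $A$. Since $\mathrm{Aff}$ is generated by gates on pairs, it is contained in $\mathrm{Alt}=\mathrm{Alt}(V)$. A *Toffoli gate* adds the product of two coordinates to a third one.

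In Sections 2.2–2.5, $f$ is a vector in an arbitrary finite-dimensional unitary representation of $\mathrm{Alt}$. For a subgroup $H$, the average $P_H=|H|^{-1}\sum_{h\in H}h$ is the orthogonal projection onto the $H$-invariant vectors. Put $D_H(f)=\|f-P_Hf\|^2$. This quantity increases with $H$. We shall often use the elementary relations

$$D_H(f)=\frac1{2|H|}\sum_{h\in H}\|hf-f\|^2,\qquad \|hf-f\|^2\le4D_H(f)\quad(h\in H),\tag{7}$$

$$\|g_1\cdots g_jf-f\|\le\sum_{i=1}^j\|g_if-f\|.\tag{8}$$

When $H=G_A$ we write $P_A$ and $D_A$. In the representation $L^2(\Omega_k,\nu)$, we have $K=\sum_Aw(A)P_A$, so $0\le K\le1$. Since $\mathrm{Alt}$ is transitive on $\Omega_k$,

$$\mathrm{Var}(f)=D_{\rm Alt}(f),\qquad\mathcal E(f,f)=\sum_Aw(A)D_A(f).\tag{9}$$

2.2. *Preliminary spectral estimates.* For $v\in V\setminus\{0\}$, let $\widetilde B_v$ be the abelian group generated by the $N/2$ transpositions $(x,x+v)$. Let $B_v$ be its subgroup of even elements, and write $P_v=P_{B_v}$. A *plane* is a two-dimensional linear subspace of $V$.

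LEMMA 2.1. *For every plane $W$, the operator $\mathcal L_W=\sum_{v\in W\setminus\{0\}}(1-P_v)$ has its spectrum in $\{0\}\cup[3/2,3]$.*

PROOF. The three groups $\widetilde B_v$ lie in $\Gamma=\prod_X\mathrm{Sym}(X)$, where $X$ runs over the $N/4\ge16$ cosets of $W$. Every irreducible representation of $\Gamma\cap\mathrm{Alt}$ occurs in the restriction of one of $\Gamma$. It is therefore enough to work in an irreducible representation $\bigotimes_X\rho_X$ of $\Gamma$, and to show there that each eigenvalue of $\sum_vP_v$ is equal to $3$ or is at most $3/2$.

Let $P^+_{v,X}$ be the average over the four elements of $\widetilde B_v\cap\mathrm{Sym}(X)$. Let $P^-_{v,X}$ be the same average with each element multiplied by its sign. Then

$$P_v=P_v^++P_v^-,\qquad P_v^\pm=\bigotimes_XP^\pm_{v,X}.$$

In the five irreducible representations of $\mathrm{Sym}(X)\cong S_4$, these projections are as follows.

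(i) In the trivial representation, $P^+_{v,X}=1$ and $P^-_{v,X}=0$.

(ii) In the standard representation, $P^-_{v,X}=0$. The three operators $P^+_{v,X}$ project onto the orthogonal vectors $(1,1,-1,-1)$, $(1,-1,1,-1)$ and $(1,-1,-1,1)$.

(iii) In the products of these two representations with the sign, the roles of $+$ and $-$ are interchanged.

(iv) The two-dimensional representation factors through the action of $S_4$ on the three pairings of $X$. Both transpositions with direction $v$ act as the reflection fixing a unit vector $a_v$, and $\langle a_u,a_v\rangle=-1/2$ for $u\ne v$. Thus $P^+_{v,X}$ projects onto $a_v$, and $P^-_{v,X}$ onto the perpendicular line.

Suppose first that the $P_v^-$ vanish. Then the $P_v$ either all vanish, or project onto three unit vectors with a common scalar product

$$\beta\in\{0\}\cup\{(-1/2)^j:j\ge0\}\subset\{1\}\cup[-1/2,1/4].\tag{10}$$

The nonzero eigenvalues of $\sum_vP_v$ are among those of the Gram matrix, namely $1+2\beta,\,1-\beta,\,1-\beta$. The claim follows from (10). The same argument applies when the $P_v^+$ vanish.

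In the remaining case, every $\rho_X$ is of type (iv). Each $P_v$ then has rank two. For $u\neq v$, the matrix of scalar products between the two product bases has diagonal entries of modulus $2^{-N/4}$ and off-diagonal entries of modulus $(\sqrt3/2)^{N/4}$. Hence

$$\|P_uP_v\|\le2^{-16}+(3/4)^8<1/4.$$

The norm of $\sum_vP_v$ equals that of the block matrix $(P_uP_v)_{u,v}$, which is at most $1+2\cdot\frac14$. $\square$

The interval $[-1/2,1/4]$ is the one that appears, for three blocks, in the proof of Proposition 2.2 of [6]. It is closed under multiplication, which is why exponentially many blocks can be averaged simultaneously at no cost.

2.3. *The block-average dynamics.* Consider the chain which chooses a uniform nonzero $v$ and applies a uniform element of $B_v$. Apart from the parity constraint and the exclusion of $v=0$, this is the swap-or-not shuffle of Hoang, Morris and Rogaway [18]. Its relaxation time on the whole group is at most $4$.

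PROPOSITION 2.2. *For every $f$,*

$$D_{\rm Alt}(f)\le\frac4{N+2}\sum_{v\ne0}D_{B_v}(f).\tag{11}$$

PROOF. We use Caputo's form [8] of the reduction to three blocks, as is done in [3] for Pauli rotations. Let $\mathcal L=\sum_{v\ne0}(1-P_v)$. Two distinct nonzero vectors lie in exactly one plane, and each nonzero vector lies in $(N-2)/2$ planes. Lemma 2.1 gives $\mathcal L_W^2\ge\frac32\mathcal L_W$, so that

$$\mathcal L^2=\mathcal L+\sum_W(\mathcal L_W^2-\mathcal L_W)\ge\mathcal L+\frac12\sum_W\mathcal L_W=\frac{N+2}4\,\mathcal L.$$

All nonzero eigenvalues of $\mathcal L$ are thus at least $(N+2)/4$.

It remains to see that the groups $B_v$ generate $\mathrm{Alt}$, so that the kernel of $\mathcal L$ consists of the invariant vectors. Any three points can be written as $x,x+u,x+v$. Choose $y,z$ so that $x,y,z$ lie in different cosets of the plane spanned by $u,v$. The commutator of $(x,x+u)(y,y+u)\in B_u$ and $(x,x+v)(z,z+v)\in B_v$ is a $3$-cycle on the three given points. $\square$

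2.4. *From block averages to a single gate.* The characters of $B_v$ are indexed by Boolean functions. We show that a random conjugate of a Toffoli gate tends to increase the degree of such a function. An almost invariant vector then cannot put much weight on nontrivial characters. Arguments of this type are familiar from proofs of relative property (T); see Shalom [25]. Expanders built from polynomial maps in odd characteristic are studied by Caprace and Kassabov [7].

Let $m=n-1\ge5$ and $U=\mathbb F_2^m$. Every $\varphi:U\to\mathbb F_2$ has a unique expansion $\sum_Ic_Ix_I$ in the monomials $x_I=\prod_{i\in I}x_i$. Its degree does not depend on the choice of linear coordinates. Choose $z\in U$ uniformly, and then two independent uniform linear forms $a,b$ vanishing at $z$. Define the random involution

$$\theta(x)=x+a(x)b(x)z.\tag{12}$$

LEMMA 2.3. *If $\varphi$ has degree $d$, with $1\le d\le m-4$, then*

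$$\mathbb P(\deg(\varphi\circ\theta)>d)-\mathbb P(\deg(\varphi\circ\theta)<d)\ge1/5.\tag{13}$$

PROOF. We have $\varphi\circ\theta=\varphi+ab\,\varphi_z$, where $\varphi_z(x)=\varphi(x+z)+\varphi(x)$ has degree at most $d-1$. For $|J|=d-1$, the coefficient of $x_J$ in $\varphi_z$ is $\sum_{j\notin J}z_jc_{J\cup\{j\}}$, which is linear in $z$. Fix $I$ with $|I|=d$ and $c_I=1$. If $z$ is supported in $I$ and $i\in I$, the coefficient of $x_{I\setminus\{i\}}$ equals $z_i$. The linear map sending $z$ to the part of $\varphi_z$ of degree $d-1$ therefore has rank at least $d$. Consequently, $\varphi_z$ is nonzero of degree $d-1$ with probability at least $1-2^{-d}$.

Next, let $\psi=\sum_Jc'_Jx_J$ be nonzero of degree $e$ on a space of dimension $m'$, and let $a=\sum_ia_ix_i$ be a uniform linear form on it. For $|L|=e+1$, the coefficient of $x_L$ in $a\psi$ is $\sum_{i\in L}a_ic'_{L\setminus\{i\}}$, which is linear in $a$. Fix $J$ with $|J|=e$ and $c'_J=1$. If $a$ is supported outside $J$ and $j\notin J$, the coefficient of $x_{J\cup\{j\}}$ equals $a_j$. Hence $a\psi$ has degree $e+1$ with probability at least $1-2^{e-m'}$.

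Given $z\ne0$, the functions $\varphi_z,a,b$ are defined on $U/\{0,z\}$, which has dimension $m-1$. Apply the last estimate there, first with $e=d-1$ and then with $e=d$. Since $d\le m-4$,

$$\mathbb P(\deg(\varphi\circ\theta)=d+1)\ge(1-2^{-d})\cdot\frac{15}{16}\cdot\frac78.$$

For $d\ge2$ this exceeds $3/5$, and (13) follows. For $d=1$ it exceeds $1/5$, and the degree cannot decrease because $\varphi\circ\theta$ is not constant. $\square$

PROPOSITION 2.4. *Let $\theta_0$ be any Toffoli gate, and let $\delta$ be the maximum of $\|gf-f\|$ over $g\in\mathrm{Aff}\cup\{\theta_0\}$. Then $D_{\rm Alt}(f)^{1/2}\le102\,\delta$. In particular,*

$$D_{\rm Alt}(f)\le C\big(D_{\rm Aff}(f)+\|\theta_0f-f\|^2\big).\tag{14}$$

PROOF. By (8), every conjugate of $\theta_0$ by an affine map moves $f$ by at most $3\delta$. All Toffoli gates are such conjugates.

Write $V=U\times\mathbb F_2$, and let $B=B_v$ for $v=(0,1)$. Its elements are the maps $s_h(x,y)=(x,y+h(x))$, where $h:U\to\mathbb F_2$ satisfies $\sum_xh(x)=0$. Its characters are

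$$\chi_\varphi(s_h)=(-1)^{\sum_x\varphi(x)h(x)},$$

indexed by the functions $\varphi:U\to\mathbb F_2$ modulo constants. Let $f=\sum_\varphi f_\varphi$ be the corresponding orthogonal decomposition, and put $u(\varphi)=\|f_\varphi\|$. From now on, sums run over nonconstant classes $\varphi$. Set

$$\sigma^2=\sum_\varphi u(\varphi)^2=D_B(f),\qquad\sigma_*^2=\sum_{\deg\varphi\ge m-3}u(\varphi)^2.$$

We first bound $\sigma$ in terms of $\sigma_*$. Extend the map (12) to $V$ by fixing the last coordinate. If $z\ne0$ and $a,b$ are linearly independent, it is a linear conjugate of $\theta_0$. Otherwise it is linear. In either case $\|\theta f-f\|\le3\delta$. Since $\theta s_h\theta=s_{h\circ\theta}$, the $\varphi$-component of $\theta f$ is $\theta f_{\varphi\circ\theta}$. Therefore

$$\sum_\varphi\big(u(\varphi)-u(\varphi\circ\theta)\big)^2\le9\delta^2.$$

Let $\epsilon_\theta(\varphi)\in\{-1,0,1\}$ be the sign of $\deg(\varphi\circ\theta)-\deg\varphi$. As $\theta$ is an involution, $\epsilon_\theta(\varphi\circ\theta)=-\epsilon_\theta(\varphi)$. The Cauchy–Schwarz inequality gives

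$$\sum_\varphi\epsilon_\theta(\varphi)u(\varphi)^2=\frac12\sum_\varphi\epsilon_\theta(\varphi)\big(u(\varphi)^2-u(\varphi\circ\theta)^2\big)\le3\delta\sigma.$$

Averaging over $\theta$ and using Lemma 2.3, we obtain

$$\tfrac15(\sigma^2-\sigma_*^2)-\sigma_*^2\le3\delta\sigma.\tag{15}$$

To bound $\sigma_*$, let $h=a_1a_2a_3$, where the $a_i$ are independent uniform affine functions on $U$. Then $h$ is zero or is the indicator of an affine subspace of codimension $j\le3$. Thus $s_h\in B$, and $s_h$ is either the identity or an affine conjugate of $(x,y)\mapsto(x,y+x_1\cdots x_j)$. The latter map is affine for $j\le1$ and is a Toffoli gate for $j=2$. For $j=3$ it is a product of four Toffoli gates: add $x_3x_4$ to $y$, add $x_1x_2$ to $x_4$, and repeat both operations. Hence $\|s_hf-f\|\le12\delta$.

Suppose that $\deg\varphi\ge m-3$, and let $x_I$ be a monomial of $\varphi$ of maximal degree. The monomial $x_{I^c}$ is a product of three affine functions, some possibly equal to $1$. Moreover $\sum_x\varphi(x)x_{I^c}=1$, since this sum is the coefficient of $x_1\cdots x_m$ in $\varphi x_{I^c}$. So the trilinear form $\sum_x\varphi a_1a_2a_3$ is not identically zero. Revealing the $a_i$ one at a time shows that it equals $1$ with probability at least $1/8$. It follows that

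$$144\delta^2\ge\mathbb E\|s_hf-f\|^2=4\sum_\varphi u(\varphi)^2\,\mathbb P(\chi_\varphi(s_h)=-1)\ge\tfrac12\sigma_*^2.$$

With (15), this gives $\sigma^2\le15\delta\sigma+1728\delta^2$, and so $\sigma\le50\delta$.

Finally, every $B_v$ has the form $gBg^{-1}$ with $g$ linear. Hence $D_{B_v}(f)^{1/2}=D_B(g^{-1}f)^{1/2}\le51\delta$. Proposition 2.2 gives the first assertion, and (14) follows from (7). $\square$

2.5. *Comparison estimates.* We now bound $D_{\rm Aff}$ by gates on pairs, beginning with wires on a line. Estimates of this kind for linear and Clifford circuits are known [2, 3, 21]. We include a direct proof by Nachtergaele's martingale method [22].

LEMMA 2.5. *For every $f$,*

$$D_{\rm Aff}(f)\le C\sum_{i=1}^{n-1}D_{\{i,i+1\}}(f).\tag{16}$$

PROOF. Let $\mathrm{GL}[i,j]$ be the group of invertible linear maps of the wires in $\{i,\dots,j\}\cap[n]$, fixing the other wires. For $m\le n$, let $E_m$ and $F_m$ be the averages over $\mathrm{GL}[1,m]$ and $\mathrm{GL}[m-8,m]$, with $E_m=1$ for $m\le0$. We claim that

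$$\|E_{m-1}F_mE_{m-1}-E_m\|\le1/36.\tag{17}$$

For $m\le9$ the left side is zero, so assume $m\ge10$.

The group $\mathrm{GL}[1,m]$ acts transitively on the pairs $(x,a)$, where $x\in\mathbb F_2^m$ and $a$ is a linear form with $a(x)=1$. Let $o$ be the pair consisting of the last basis vector and the last coordinate form. Its stabilizer is $H=\mathrm{GL}[1,m-1]$. Both operators in (17) are averages with respect to probabilities that are constant on each double coset $HgH$. The double coset of $g$ is determined by the $H$-orbit of $go$. The norm in (17) is therefore at most the $\ell^1$ distance between the laws of this orbit for $g$ uniform in $\mathrm{GL}[m-8,m]$ and for $g$ uniform in $\mathrm{GL}[1,m]$.

Separate the last coordinates, writing $x=(x',x_m)$ and $a=(a',a_m)$, so that $a'(x')=1+a_mx_m$. The pairs with $x'\ne0$ and $a'\ne0$ form four $H$-orbits, indexed by $(x_m,a_m)$. Under either law, $go$ is uniform among the $(2^{j+1}-1)2^j$ pairs supported on the last $j+1$ wires, with $j=8$ or $j=m-1$. Each of the four orbits contains at least $(2^j-1)(2^{j-1}-1)$ of these pairs, and so has probability at least $\frac14(1-3\cdot2^{-8})$. The $\ell^1$ distance is thus at most $6\cdot2^{-8}<1/36$, which proves (17).

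The vectors $d_m=(E_{m-1}-E_m)f$ are orthogonal. Put $\Sigma=\sum_m\|d_m\|^2=D_{\mathrm{GL}[1,n]}(f)$. By (17), $\|F_md_m\|\le\|d_m\|/6$. Since $F_m$ commutes with $E_m$ and $E_{m-9}$, the vector $F_md_m$ lies in the range of $E_{m-9}-E_m$. Hence

$$\|d_m\|^2=\langle d_m,f\rangle=\langle d_m,f-F_mf\rangle+\Big\langle F_md_m,\sum_{j=m-8}^md_j\Big\rangle.$$

Summing over $m$ and using the Cauchy–Schwarz inequality,

$$\Sigma\le\Sigma^{1/2}\Big(\sum_m\|f-F_mf\|^2\Big)^{1/2}+\frac16\Sigma^{1/2}(9\Sigma)^{1/2}.$$

Thus $\Sigma\le4\sum_m\|f-F_mf\|^2$. Each element of $\mathrm{GL}[m-8,m]$ is a product of boundedly many gates on adjacent wires of that interval. By (7) and (8), $\Sigma$ is bounded by the right side of (16).

It remains to include the translations. They form a normal subgroup of $\mathrm{Aff}$, so their average commutes with $E_n$, and the product of the two is $P_{\rm Aff}$. That average is itself the product of the commuting averages over the flips of single wires. Now use $1-PQ\le(1-P)+(1-Q)$, which holds for commuting projections. $\square$

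We pass from a line to a tree by means of Sekanina's ordering [24].

LEMMA 2.6. *Let $\mathcal T$ be a tree on $[n]$. There is an ordering $x_1,\dots,x_n$ of the wires such that the path $\gamma_i$ from $x_i$ to $x_{i+1}$ has at most three edges, and each edge lies on at most two of these paths. Moreover,*

$$D_{\{x_i,x_{i+1}\}}(f)\le C\sum_{e\in\gamma_i}D_e(f),\qquad D_{\rm Aff}(f)\le C\sum_{e\in\mathcal T}D_e(f).\tag{18}$$

PROOF. Choose a root and make a depth-first tour, at times $0,\dots,2n-2$, crossing each edge twice. List a vertex of even depth at its first visit and a vertex of odd depth at its last visit.

At time $2j-1$ the tour is at odd depth. If its next step goes down, a vertex is listed at time $2j$. If it goes up, a vertex is listed at time $2j-1$. The root is listed at time $0$, so consecutive listing times differ by at most three. The corresponding portions of the tour share no steps and contain the paths $\gamma_i$. This proves the first assertion.

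A gate on $\{x_i,x_{i+1}\}$ is a product of at most five gates on the edges of $\gamma_i$: bring the two wires together by swaps, apply the gate, and undo the swaps. With (7) and (8), this gives the first bound in (18). The second follows from Lemma 2.5, applied in the order $x_1,\dots,x_n$. $\square$

The minimum cut enters through the last comparison. For a pair $e$ of wires, put $c(e)=\sum_{A\supset e}w(A)$.

LEMMA 2.7. *There is a random tree $\mathcal T$ on $[n]$, taking at most $n^2$ values, such that $\mathbb P(e\in\mathcal T)\le2c(e)/\kappa$ for every pair $e$.*

PROOF. The theorem of Nash-Williams [23] and Tutte [26] implies that every $2q$-edge-connected multigraph has $q$ edge-disjoint spanning trees. Every cut has $c$-weight at least $\kappa$, so this applies to the multigraph with $\lceil2qc(e)/\kappa\rceil$ copies of each $e$. A uniform choice among the $q$ trees gives $\mathbb P(e\in\mathcal T)\le2c(e)/\kappa+1/q$. Take a subsequential limit as $q\to\infty$. By Carathéodory's theorem, the same edge probabilities can be realized with at most $\binom n2+1$ trees. $\square$

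2.6. *Proof of the upper bounds in Theorems 1.1 and 1.2.* Let $f$ be a function on $\Omega_k$. Average (18) over the tree of Lemma 2.7. Since $D_e\le D_A$ for $e\subset A$,

$$D_{\rm Aff}(f)\le\frac C\kappa\sum_ec(e)D_e(f)\le\frac{3C}\kappa\,\mathcal E(f,f).\tag{19}$$

For $k\le3$, the affine group is transitive on $\Omega_k$, and (19) is the required bound. In general, (9) shows that some triple $A$ satisfies $D_A(f)\le\mathcal E(f,f)/p$. Apply (14) with a Toffoli gate on this triple. Together with (7) and (19), this yields

$$\mathrm{Var}(f)\le C\Big(\frac1\kappa+\frac1p\Big)\mathcal E(f,f),\tag{20}$$

which proves the upper bound in (2).

Since $K\ge0$ and $|\Omega_k|\le2^{nk}$, we also have

$$\Big|\frac{K^t(\eta,\xi)}{\nu(\xi)}-1\Big|\le|\Omega_k|\,\|K^t-P_{\rm Alt}\|\le2^{nk}e^{-t/\tau(k,w)}.\tag{21}$$

The upper bound in (3) follows.

2.7. *Proof of the upper bound in Theorem 1.3.* The architecture that picks a uniform entry of the list $A_1,\dots,A_J$ has $\kappa,p\ge1/J$. By (20),

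$$\mathrm{Var}(f)\le C\sum_{j=1}^JD_{A_j}(f).\tag{22}$$

We combine this with the detectability lemma, whose short proof from [1] we recall. Number the sets so that $M=P_{A_J}\cdots P_{A_1}$. Let $f_0=f$ have mean zero, and put $f_j=P_{A_j}f_{j-1}$.

For a fixed $i$, the quantity $\|(1-P_{A_i})f_j\|$ vanishes at $j=i$. In passing from $j-1$ to $j$, it does not increase if $A_j\cap A_i=\varnothing$, because the two projections commute. Otherwise it increases by at most $\|f_j-f_{j-1}\|$. Each set meets at most $3r$ sets of the list. Therefore

$$\sum_iD_{A_i}(Mf)\le9r^2\sum_j\|f_j-f_{j-1}\|^2=9r^2\big(\|f\|^2-\|Mf\|^2\big).$$

Applying (22) to $Mf$ proves (4). The upper bound on the number of rounds follows as in (21).

2.8. *Proof of the upper bound in Theorem 1.4.* Here $p=1$. As in [5, 16], we first wait until the strings are in general position. We then use Proposition 2.4 simultaneously on many short blocks of wires. The waiting time is estimated by a duality, which parallels the domain wall representation used for quantum circuits [11].

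LEMMA 2.8. *Let $I\subset[n]$ with $|I|\ge\ell\ge1$, and let $t\ge C(R+\ell/\kappa)$. After $t$ steps, the images of two distinct strings agree on $I$ with probability at most $2^{1-\ell}$.*

PROOF. Let $\chi_S$ be the indicator that the two strings agree on $S$. If $A\notin\partial S$, then $P_A\chi_S=\chi_S$. A uniform gate on $A$ turns a nonzero difference on $A$ into a uniform nonzero difference. Hence, for $A\in\partial S$,

$$P_A\chi_S=(1-\beta)\chi_{S\cup A}+\beta\chi_{S\setminus A},\qquad\beta=(2^{|A\setminus S|}-1)/7.$$

It follows that $K^t\chi_I=\mathbb E\chi_{S_t}$, for a Markov chain $S_t$ started at $I$ and absorbed at $\varnothing$ and $[n]$. When the chosen triple meets $S_t$ in one wire, $|S_t|$ changes by $+2$ or $-1$, with probabilities $4/7$ and $3/7$. When it meets $S_t$ in two wires, the change is $+1$ or $-2$, with probabilities $6/7$ and $1/7$.

In particular $2^{-|S_t|}$ is a martingale, and $\mathbb P(S_t=\varnothing)\le2^{-\ell}$. Since $\chi_{[n]}=0$, it remains to bound the probability that $S_t$ is not absorbed. Define

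$$b_j=\sum_{i=1}^j\frac{(1.1)^{i-j}}{\kappa_i}\quad(0\le j<n),\qquad\Phi(j)=\sum_{i=j}^{n-1}b_i\quad(0\le j\le n).$$

Then $0\le\Phi\le11R$. For $1\le j<n$ we have $1/\kappa_j\le b_j\le11/\kappa$ and $b_{j-1}\le1.1\,b_j$.

Suppose that $|S_t|=j$ and that a triple in $\partial S_t$ is chosen. The increment of $\Phi(|S_t|)$ is at most $b_jZ$, where $Z$ takes the values $-1,\,1.1$ in the first case above and $-1,\,2.31$ in the second, with the stated probabilities. In both cases $|Z|\le3$ and $\mathbb EZ\le-1/10$. With $\alpha=\kappa/2000$,

$$\mathbb Ee^{\alpha b_jZ}\le1-\frac{\alpha b_j}{10}+9\alpha^2b_j^2\le1-\frac{\alpha b_j}{20}.$$

Such a triple is chosen with probability at least $\kappa_j\ge1/b_j$. Before absorption, each step therefore multiplies $e^{\alpha\Phi(|S_t|)}$ by at most $1-\alpha/20$ in conditional expectation. The probability of no absorption by time $t$ is at most $e^{11\alpha R-\alpha t/20}$, and this is at most $2^{-\ell}$ for the stated $t$. $\square$

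Fix an integer $\ell$ with $6\le\ell\le n$ and $k\le2^\ell-2$. For each value of the tree in Lemma 2.7, cut the ordering of Lemma 2.6 into consecutive blocks of between $\ell$ and $2\ell$ wires. Let $\mathcal G_{\mathcal T}$ be the set of $\eta\in\Omega_k$ whose $k$ strings have distinct restrictions to each of these blocks. Put

$$\mathcal G=\bigcap_{\mathcal T}\mathcal G_{\mathcal T},\qquad Q=n\,4^{\ell k}.$$

LEMMA 2.9. *Assume $\nu(\mathcal G)\ge1/2$. Let $f\ge0$ vanish outside $\mathcal G$, with $\nu[f]\le1$ and $\nu[f^2]\ge4Q^s$ for an integer $s\ge0$. Then*

$$\mathcal E(f,f)\ge\frac{\kappa(s+1)}C\,\nu[f^2].\tag{23}$$

PROOF. Fix $\mathcal T$. For each of its blocks $I$, let $H_I=\mathrm{Alt}(\mathbb F_2^I)$. The set $\mathcal G_{\mathcal T}$ is a Cartesian product over the blocks. Its factors have size at most $4^{\ell k}$, and $H_I$ acts transitively on the factor indexed by $I$.

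On functions supported in $\mathcal G_{\mathcal T}$, let $\Pi$ be the spectral projection of $\sum_I(1-P_{H_I})$ for the eigenvalues $0,\dots,s$. Its range is spanned by functions of at most $s$ factors, so its rank is at most $Q^s$. It commutes with the transitive group $\prod_IH_I$, so its diagonal is constant. In the norm of $L^2(\nu)$, this gives

$$\|\Pi\mathbf 1_\eta\|^2\le\frac{Q^s}{|\mathcal G_{\mathcal T}|\,|\Omega_k|},\qquad\eta\in\mathcal G_{\mathcal T}.$$

By the triangle inequality, $\|\Pi f\|^2\le Q^s/\nu(\mathcal G_{\mathcal T})\le\nu[f^2]/2$. All remaining eigenvalues are at least $s+1$. Hence

$$\sum_ID_{H_I}(f)\ge\frac{s+1}2\,\nu[f^2].\tag{24}$$

For the opposite comparison, let $D_e^*$ be the minimum of $D_A(f)$ over triples $A\supset e$. Then $D_e(f)\le D_e^*$ and, since $p=1$, $\sum_ec(e)D_e^*\le3\mathcal E(f,f)$.

Consider a block $I=\{x_i,\dots,x_j\}$. Choose $e\in\gamma_i$ and a triple $A$ attaining $D_e^*$. The swaps inside $A$ and along $\gamma_i\cup\gamma_{i+1}$ generate all permutations of the wires involved, of which there are at most eight. A Toffoli gate on $\{x_i,x_{i+1},x_{i+2}\}$ is therefore a product of boundedly many gates on $A$ and on these edges. Apply (14) and (16) on the wires of $I$, and then the first bound in (18). We get

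$$D_{H_I}(f)\le C\sum_{l=i}^{j-1}\sum_{e\in\gamma_l}D_e^*.$$

So the left side of (24) is at most $C\sum_{e\in\mathcal T}D_e^*$. Averaging over $\mathcal T$ proves (23). $\square$

We can now prove (5). Put $\Lambda=k/\kappa$, so that $\Lambda\ge nk/3\ge4$. Let $\ell=\lceil C_0\log_2\Lambda\rceil$, where $C_0\ge3$ is a universal constant to be chosen. Then $\ell\ge6$ and $k\le2^\ell-2$. If $\ell>n$, the upper bound in (3), with $\varepsilon=1/2$, already gives (5). Assume therefore that $\ell\le n$.

There are at most $n^3$ blocks in all. By Lemma 2.8, at any time after $t_0=\lceil C(R+\ell/\kappa)\rceil$, the chain lies outside $\mathcal G$ with probability at most $\zeta=n^3k^22^{-\ell}$. Letting the time tend to infinity gives $\nu(\mathcal G)\ge1-\zeta$, which is at least $1/2$ for large $C_0$.

Let $f_t$ be the density, with respect to $\nu$, of the state at time $t_0+t$ on the event that the chain stays in $\mathcal G$ throughout $[t_0,t_0+t]$. Then $f_{t+1}=\mathbf 1_{\mathcal G}Kf_t$. Since $K^2\le K$, the numbers $u_t=\nu[f_t^2]$ satisfy

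$$u_{t+1}\le u_t-\mathcal E(f_t,f_t),\qquad u_0\le2^{nk}\le Q^n.$$

We argue as in the spectral profile method [14]. By Lemma 2.9, the nonincreasing sequence $u_t$ spends at most $1+C\log Q/(\kappa(s+1))$ steps in $[4Q^s,4Q^{s+1})$. Sum over $0\le s<n$ and use $\log Q\le C\ell k$. We find that $u_{t_1}\le4$ for some $t_1\le C\ell\Lambda\log n$, with $C$ independent of $C_0$. The discarded mass satisfies

$$1-\nu[f_{t_1}]\le(t_1+1)\zeta\le C\ell\Lambda^72^{-\ell}\le1/8,$$

provided $C_0$ is large enough.

By Theorem 1.1, after $t_2=\lceil C/\kappa\rceil$ further steps we have $\|K^{t_2}f_{t_1}-\nu[f_{t_1}]\|\le1/4$. The density of the original chain at time $t_0+t_1+t_2$ is then within $\frac14+\frac18+\frac18$ of $1$ in $L^1(\nu)$. This proves (5).

In a cube of $\mathbb Z^d$, a set of $j\le n/2$ vertices has at least $j^{1-1/d}$ boundary edges [4]. Each edge lies in a connected triple, each such triple contains two edges, and there are at most $C_dn$ such triples. Thus $\kappa_j\ge(j\wedge(n-j))^{1-1/d}/(C_dn)$. Hence $1/\kappa\le C_dn$ and $R\le C_dn^{1+1/d}$, and the upper bound in (6) follows.

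**3. Lower bounds.** The two parameters in $\lambda$ correspond to two approximate conservation laws. Strings that agree on one side of a cut continue to do so until a gate crosses the cut. Four strings with sum zero keep this property until a gate on three wires is applied. Throughout, $S$ is a set with $w(\partial S)=\kappa$ and $1\le|S|\le n/2$.

3.1. *Proof of the lower bound in Theorem 1.1.* Let $f$ be the indicator that $\eta_1$ and $\eta_2$ agree outside $S$. This function is not constant, and $D_A(f)=0$ unless $A\in\partial S$. Since $D_A(f)\le\mathrm{Var}(f)$ for every $A$, we have $\mathcal E(f,f)\le\kappa\mathrm{Var}(f)$.

For $k\ge4$, let $f$ be the indicator that $\eta_1+\eta_2+\eta_3+\eta_4=0$. It is nonconstant and invariant under affine maps, so $\mathcal E(f,f)\le p\,\mathrm{Var}(f)$. Together these give $\tau(k,w)\ge1/\lambda$.

3.2. *Proof of the lower bounds in Theorems 1.2 and 1.3.* Let $t=T_\infty(k,w,\varepsilon)$. Since $\lambda\le1/2$, we have $1-\lambda\ge4^{-\lambda}$. By Section 3.1, $K$ has a mean-zero eigenfunction $f$ with eigenvalue at least $1-\lambda$. The definition of $t$ gives $\|K^tf\|_\infty\le\varepsilon\|f\|_\infty$. Hence $4^{-\lambda t}\le\varepsilon$, that is,

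$$t\ge\frac{\log(1/\varepsilon)}{\lambda\log4}.\tag{25}$$

For the term $nk$, we impose many conserved constraints at once. Let $j=\lceil k/8\rceil$. Then $2j\le k$ and $4j\le N/2$, and also $4j\le k$ when $k\ge4$.

If $\lambda=\kappa$, let $\mathcal B$ be the event that $\eta_{2i-1}$ and $\eta_{2i}$ agree outside $S$ for every $i\le j$. Otherwise $k\ge4$ and $\lambda=p$, and we let $\mathcal B$ be the event that each of the first $j$ disjoint quadruples of consecutive strings has sum zero. Both events are nonempty, as one sees by taking distinct cosets of a suitable line or plane.

Reveal the strings in order. Under $\nu$, the last string of each pair or quadruple is conditionally uniform on at least $N/2$ points. At most $2^{n/2}$ of these satisfy the constraint. Since $n\ge6$,

$$\tfrac32\,\nu(\mathcal B)\le\tfrac32\,2^{-nj/3}\le2^{-nk/48}.\tag{26}$$

A chain started in $\mathcal B$ stays there for $t$ steps with probability at least $(1-\lambda)^t$. Thus $4^{-\lambda t}\le(1+\varepsilon)\nu(\mathcal B)\le2^{-nk/48}$, and $t\ge nk/(96\lambda)$. With (25), this completes the proof of Theorem 1.2.

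For Theorem 1.3, use the first event with $S=\{1\}$, for which (26) still holds. In one round, all gates involving wire $1$ equal the identity with probability at least $(8!)^{-r}$. If $t$ rounds give multiplicative error at most $1/2$, then $(8!)^{-rt}\le2^{-nk/48}$. This is the required bound.

3.3. *Proof of the lower bound in Theorem 1.4.* In this subsection, constants may depend on $d$. Start with two strings that differ only at one corner of the cube. If they differ at the opposite corner at time $t$, then the circuit contains a time-ordered sequence of $j=\lceil n^{1/d}/4\rceil$ triples, the first containing the initial corner and each meeting the next. There are at most $C^j$ such sequences, and each triple has probability at most $C/n$. The event therefore has probability at most

$$\binom tj\Big(\frac Cn\Big)^j\le\Big(\frac{Cet}{nj}\Big)^j.$$

Under $\nu$, two strings differ at a given wire with probability greater than $1/2$. It follows that

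$$T_{\rm TV}(k,w)\ge n^{1+1/d}/C.\tag{27}$$

Finally, we count the permutations computed by $t$ gates. For each wire, record the ordered list of the gates that involve it, together with their triples. These lists determine the permutation. Indeed, if two circuits have the same lists, the first gate of one is preceded in the other only by gates on disjoint wires. It can thus be moved to the front, and we conclude by induction.

The $n$ lists have total length $3t$, and each entry has boundedly many possible values. So $K^t(\eta,\cdot)$ is supported on at most $C^{t+n}$ states. At $t=T_{\rm TV}(k,w)$, this number must be at least $\frac34|\Omega_k|\ge\frac34(N/e)^k$. Hence $t+n\ge nk/C$. Since (27) gives $n\le Ct$, we obtain $t\ge nk/C$, and (6) is proved.

## REFERENCES

[1] Anshu, A., Arad, I. and Vidick, T. (2016). Simple proof of the detectability lemma and spectral gap amplification. *Phys. Rev. B* **93** 205142.

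[2] Anshu, A., Balasubramanian, S., Haferkamp, J., Harrow, A. W. and Tan, X. (2026). Depth-1 expanders on the unitary group and applications. arXiv:2609.01605.

[3] Baer, T. and Haah, J. (2026). Random unitary circuits with constant spectral gap. arXiv:2607.20919.

[4] Bollobás, B. and Leader, I. (1991). Edge-isoperimetric inequalities in the grid. *Combinatorica* **11** 299–314.

[5] Brodsky, A. and Hoory, S. (2008). Simple permutations mix even better. *Random Structures Algorithms* **32** 274–289.

[6] Cancrini, N., Caputo, P. and Martinelli, F. (2006). Relaxation time of $L$-reversal chains and other chromosome shuffles. *Ann. Appl. Probab.* **16** 1506–1527.

[7] Caprace, P.-E. and Kassabov, M. (2023). Tame automorphism groups with property (T) and alternating quotients. *Trans. Amer. Math. Soc.* **376**.

[8] Caputo, P. (2008). On the spectral gap of the Kac walk and other binary collision processes. *ALEA* **4** 205–222.

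[9] Carlen, E. A., Carvalho, M. C. and Loss, M. (2003). Determination of the spectral gap for Kac's master equation and related stochastic evolution. *Acta Math.* **191** 1–54.

[10] Chen, C.-F., Haah, J., Haferkamp, J., Liu, Y., Metger, T. and Tan, X. (2024). Incompressibility and spectral gaps of random circuits. arXiv:2406.07478.

[11] Dalzell, A. M., Hunter-Jones, N. and Brandão, F. G. S. L. (2022). Random quantum circuits anticoncentrate in log depth. *PRX Quantum* **3** 010333.

[12] Feng, X. and Ippoliti, M. (2024). Dynamics of pseudoentanglement. arXiv:2403.09619.

[13] Gay, W., He, W., Kocurek, N. and O'Donnell, R. (2025). Pseudorandomness properties of random reversible circuits. arXiv:2502.07159.

[14] Goel, S., Montenegro, R. and Tetali, P. (2006). Mixing time bounds via the spectral profile. *Electron. J. Probab.* **11** 1–26.

[15] Gowers, W. T. (1996). An almost $m$-wise independent random permutation of the cube. *Combin. Probab. Comput.* **5** 119–130.

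[16] Gretta, L., He, W. and Pelecanos, A. (2025). More efficient approximate $k$-wise independent permutations from random reversible circuits via log-Sobolev inequalities. In *Proc. SODA 2025* 5582–5598.

[17] He, W. and O'Donnell, R. (2024). Pseudorandom permutations from random reversible circuits. arXiv:2404.14648.

[18] Hoang, V. T., Morris, B. and Rogaway, P. (2012). An enciphering scheme based on a card shuffle. In *Proc. CRYPTO 2012* 1–13.

[19] Hoory, S., Magen, A., Myers, S. and Rackoff, C. (2005). Simple permutations mix well. *Theoret. Comput. Sci.* **348** 251–261.

[20] Kassabov, M. (2007). Symmetric groups and expander graphs. *Invent. Math.* **170** 327–354.

[21] Liu, G. and Helsen, J. (2026). (Almost) quadruply optimal unitary designs in 1D. arXiv:2608.18650.

[22] Nachtergaele, B. (1996). The spectral gap for some spin chains with discrete symmetry breaking. *Comm. Math. Phys.* **175** 565–606.

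[23] Nash-Williams, C. St. J. A. (1961). Edge-disjoint spanning trees of finite graphs. *J. London Math. Soc.* **36** 445–450.

[24] Sekanina, M. (1960). On an ordering of the set of vertices of a connected graph. *Publ. Fac. Sci. Univ. Brno* **412** 137–142.

[25] Shalom, Y. (1999). Bounded generation and Kazhdan's property (T). *Publ. Math. Inst. Hautes Études Sci.* **90** 145–168.

[26] Tutte, W. T. (1961). On the problem of decomposing a graph into $n$ connected factors. *J. London Math. Soc.* **36** 221–230.
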